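# Strong regularization by Brownian noise for typical rough drifts: the exact threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Brownian SDE in dimension $d$ whose drift is a fixed realization of a periodic Gaussian field of regularity $\beta\in(-1,0)$ and compressibility $\wp\in[0,1]$. The equation is weakly well posed if $\beta>-1/2$, and for every $\beta>-1$ if the drift is divergence free or a gradient. In this whole range we prove that, for almost every drift, a strong solution exists if and only if $4\wp(1+\beta)^2\ge d$. Thus a typical incompressible drift of any negative regularity has no strong solution. In contrast, typical gradient drifts are strongly well posed below the Zvonkin threshold in dimensions two and three. The proof shows that the difference of two solutions moves, at small scales, like the separation of two particles in a Kraichnan flow.

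## 1. Introduction

### 1.1 Statement of the problem

We study the Stochastic Differential Equation (SDE)
$$dX_t=b(X_t)\,dt+dW_t,\qquad X_0=x\in\mathbb R^d, \tag{1.1}$$
where $W$ is a $d$-dimensional Brownian motion and $b$ is a time independent distribution of Hölder regularity $\beta\in(-1,0)$. We want to know when the solution is a function of the noise.

Two thresholds organize the theory of regularization by noise. For a noise with self-similarity index $\gamma$, scaling predicts weak well-posedness when $\beta>1-1/\gamma$. The Zvonkin method gives strong well-posedness when $\beta>1-1/(2\gamma)$. Chaudru de Raynal, Honoré and Menozzi [CHM] reached the second threshold at every level of a chain of ODEs through which a Brownian motion propagates. There $\gamma=j-1/2$ at level $j$, and the weak theory is due to [CM]. They ask whether the factor $2$ between the two rules is a true cost of strong regularization, and they expect that it is. Equation (1.1) is the first level of the chain, where the two thresholds are $-1$ and $0$.

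For (1.1), strong well-posedness holds for bounded drifts [Zv, Ve] and for suitably integrable ones [KR]. Weak well-posedness holds for $\beta>-1/2$ [FIR], and beyond under structural conditions [DD, CC]. In dimension one, pathwise uniqueness holds for $\beta>-1/2$ [BC] and for a white noise drift [HLM], while Barlow's examples [Ba] limit what can be expected below.

In higher dimension, Hess-Childs and Rowan [HR] recently proved that the threshold $0$ cannot be lowered for all drifts. They construct a time dependent planar field, smooth for $t>0$, with weak uniqueness and no strong solution. They leave open whether the same happens for generic random fields of negative regularity.

We answer this question for Gaussian fields by computing the exact threshold. It depends on the dimension and on the compressibility of the drift.

### 1.2 Notations, assumptions and main results

**Some notations.** We write $|\cdot|$ for the Euclidean and operator norms, $*$ for the transpose, and $(\nabla f)_{ij}=\partial_jf_i$. Periodic means $2\pi\mathbb Z^d$-periodic. For $a\in(0,1)$, $[f]_a$ is the Hölder seminorm and $\|f\|_{C^a}=\|f\|_\infty+[f]_a$. The heat semigroup is $P_t=e^{t\Delta/2}$.

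**The drift.** Let $\beta\in(-1,0)$ and $\wp\in[0,1]$. For $k\ne0$ set
$$\Pi_k=\wp\,\frac{kk^*}{|k|^2}+\frac{1-\wp}{d-1}\Big(I-\frac{kk^*}{|k|^2}\Big).$$
If $d=1$ we take $\wp=1$ and $\Pi_k=1$. Given independent standard Gaussian vectors $\xi_k,\xi'_k$ in $\mathbb R^d$, define
$$b(x)=\sum_{k\in\mathbb Z^d\setminus\{0\}}|k|^{-\beta-d/2}\,\Pi_k^{1/2}\big(\xi_k\cos k\cdot x+\xi_k'\sin k\cdot x\big). \tag{1.2}$$
Almost surely, $b$ has every Hölder regularity below $\beta$ and none above. The compressibility $\wp$ is the share of the variance carried by the gradient part. In particular $b$ is divergence free if $\wp=0$ and is a gradient if $\wp=1$.

**Assumption (A).** Either $\beta>-1/2$, or $\wp\in\{0,1\}$.

The drift is frozen: $\mathbb P$ and $\mathbb E$ never average over $b$. Let $X^m$ be the solution of (1.1) with the smooth drift $b^m=P_{1/m}b$. We will show that the law of $(X^m,W)$ converges.

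A *solution* of (1.1) is a pair $(X,W)$ having the limit law, defined on a filtered space on which $X$ is adapted and $W$ is a Brownian motion. Equivalently, it solves the Zvonkin-transformed equation (1.7) below, as do the virtual solutions of [FIR]. It is *strong* if $X$ is adapted to the completed filtration of $W$.

**Theorem 1 (Exact threshold for strong well-posedness).** *Assume* (A). *For almost every $b$, the following holds for every $x\in\mathbb R^d$.*

(i) *The pair $(X^m,W)$ converges in law in $C(\mathbb R_+,\mathbb R^{2d})$.*

(ii) *If $4\wp(1+\beta)^2\ge d$, then pathwise uniqueness holds, the solution is strong, and $X^m$ converges to it in probability.*

(iii) *If $4\wp(1+\beta)^2<d$, there is no strong solution. For every $t>0$, the conditional law of $X|_{[0,t]}$ given $W$ almost surely has no atom. Moreover, let $X,X'$ be solutions which are conditionally independent given $W$, and let $T_r=\inf\{t:|X'_t-X_t|\ge r\}$. Then, for all small $r$,*
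$$C^{-1}r^{2|\beta|}\le \mathbb E\,T_r\le C\,r^{2|\beta|}. \tag{1.3}$$

A second threshold governs solutions started from different points.

**Theorem 2 (Collisions).** *Assume* (A). *For almost every $b$ the following holds. Let $X,X'$ be solutions on the same filtered space, driven by the same Brownian motion and started from $x\neq x'$.*

(i) *If $4\wp(1+\beta)>d+2\beta$, they meet with probability at least $1-C|x-x'|^q$, for some $C,q>0$. This covers case* (ii) *of Theorem 1, where they stay together after meeting.*

(ii) *If $4\wp(1+\beta)\le d+2\beta$, they almost surely never meet.*

### 1.3 Related results and perspectives

**The factor 2.** If $\wp\le d/4$, case (iii) of Theorem 1 applies to every $\beta<0$ allowed by (A). This includes all divergence free drifts, and all values of $\wp$ when $d\geq4$. The gap expected in [CHM] is then the typical behaviour. It occurs for autonomous drifts and from every starting point. For divergence free drifts it fills the whole interval $(-1,0)$.

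If $\wp>d/4$, strong well-posedness extends below the Zvonkin threshold, down to and including
$$\beta_c=\tfrac12\sqrt{d/\wp}-1 .$$
For gradient drifts in dimensions $1,2,3$, this equals $-\frac12$, $\frac{\sqrt2}2-1$ and $\frac{\sqrt3}{2}-1$. The first value agrees with [BC, HLM]. For $d=2,3$, we know of no earlier strong well-posedness result for isotropic fields of negative regularity. The case $\wp=1$, $\beta=-1/2$ is a periodic version of the diffusion in a Brownian potential. It has a strong solution only if $d=1$.

**The Kraichnan model.** Both critical curves are known for flows driven by a Gaussian velocity field that is *white in time* and has spatial regularity $1+\beta$. They were found by Gawędzki and Vergassola [GV], E and Vanden-Eijnden [EV], and Le Jan and Raimond [LR]. In that model the noise is infinite dimensional and the distance between two particles is a one dimensional diffusion. In (1.1) the drift is frozen, the noise is additive and finite dimensional, and the distance is not Markov. Our contribution is to prove that the same phase diagram holds, critical cases included. For uniqueness thresholds in random Hölder velocity fields, see also [CHR].

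**A primer on the mechanism.** This paragraph is heuristic. Two solutions at distance $\ell$ need a time $\ell^{2|\beta|}$ to change their distance appreciably. The common noise carries them across a region of size $\ell$ in the much shorter time $\ell^2$. They therefore sample many nearly independent pieces of $b$ before their distance changes. For the relative motion, the frozen drift acts as a field that is white in time.

**Origin of the tools.** Expansion (1.6) is a controlled expansion in the spirit of [GIP]. We obtain it from semigroup commutators, as in [OW]. The logarithmic cut-off in the uniqueness proof comes from [YW]. Detecting non-strong solutions by slightly decorrelating the noise is an idea from the theory of noise sensitivity, see [Ts].

**What is not covered.** We do not treat $\beta=0$, nor the case $0<\wp<1$ with $\beta\le-1/2$, where defining the equation requires an enhanced drift. Nor do we treat rough drifts on the degenerate levels of the chain of [CHM]. There even a bounded drift dominates the noise at small scales, so the comparison with the free motion in Section 3 is not available.

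### 1.4 Proof of the main result: Zvonkin transform and effective dynamics of the separation

Set
$$H=1+\beta\in(0,1),\qquad s=2-2H=2|\beta|.$$
Let $\psi$ be the periodic mean zero solution of $\frac12\Delta\psi=-b$, and put
$$G=\nabla\psi,\qquad S_h(x)=G(x+h)-G(x),\qquad \Gamma(h)=8\int_{\mathbb R^d}\frac{1-\cos k\cdot h}{|k|^{d+2H}}\,\Pi_k\,dk .$$
For $\ell\in(0,1]$ let $\tau_\ell=\bar\ell^{\,2-H/4}$, where $\bar\ell$ is the power of $2$ in $[\ell,2\ell)$.

The proof rests on three statements. The first one, proved in Appendix A, contains all that we use about the randomness of $b$.

**Proposition 3 (Structure of the drift).** *The matrix $\Gamma(h)$ is symmetric and nonnegative, and $|\Gamma(h)-\Gamma(h')|\le C|h-h'|^H(|h|+|h'|)^H$. For some $c_0>0$,*
$$\operatorname{tr}\Gamma(h)=c_0(d+2H)|h|^{2H},\qquad \langle\Gamma(h)h,h\rangle=c_0(1+2H\wp)|h|^{2H+2}. \tag{1.4}$$
*Let $\nu=H(1-H)/32$. Almost surely, $G\in C^\alpha$ for all $\alpha<H$, and there is $C<\infty$ such that*
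$$\big|P_{\tau_\ell}[S_hS_h^*](x)-\Gamma(h)\big|\le C\ell^{2H+\nu}\quad\text{for all }\ell\in(0,1],\ |h|\le2\ell,\ x\in\mathbb R^d. \tag{1.5}$$

From now on we fix such a realization. Constants may depend on it, but not on the starting points. Let $L^m=\frac12\Delta+b^m\cdot\nabla$, and let $u^m$ be the smooth periodic solution of $\lambda u^m-L^mu^m=b^m$. The second statement is proved in Section 2.

**Theorem 4 (The Zvonkin map).** *For $\lambda$ large enough, $\|\nabla u^m\|_\infty\le1/2$ for all $m$, and $u^m$ converges in $C^1$ to a function $u$. Moreover, there is $\theta>H$ such that $\sigma=I+\nabla u$ satisfies*
$$|\sigma(x+h)-\sigma(x)-\sigma(x)S_h(x)|\le C|h|^\theta\quad\text{for all }x,h. \tag{1.6}$$
*In particular $\sigma\in C^\alpha$ for all $\alpha<H$.*

**Proof of Theorem 1 (i).** The maps $\Phi^m(x)=x+u^m(x)$ and $\Phi(x)=x+u(x)$ are uniformly bi-Lipschitz bijections of $\mathbb R^d$. By Itô's formula, $X^m$ satisfies the equation
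$$\Phi(X_t)=\Phi(x)+\lambda\int_0^tu(X_v)\,dv+\int_0^t\sigma(X_v)\,dW_v \tag{1.7}$$
with $\Phi^m,u^m,\nabla\Phi^m$ in place of $\Phi,u,\sigma$.

In the variable $Y=\Phi(X)$, (1.7) is an SDE with bounded continuous coefficients and uniformly elliptic diffusion matrix. Such an SDE has a weak solution which is unique in law [SV, Theorem 7.2.1]. Since $\sigma$ is invertible, $W$ can be recovered from $Y$, so the law of $(X,W)$ is unique as well.

The coefficients of the equations for $\Phi^m(X^m)$ are uniformly bounded and converge uniformly. Hence the laws of $(X^m,W)$ are tight, and every limit point solves (1.7). This proves (i), and identifies the solutions of (1.1) with those of (1.7). ∎

For $\delta\in[0,1/2]$, a *$\delta$-pair* consists of two solutions $(X,W)$ and $(X',W')$ on the same filtered space, with arbitrary starting points, such that $\langle W^i,W'^j\rangle_t=(1-\delta)\mathbf 1_{i=j}\,t$. When $\delta=0$ we have $W=W'$. We write $h_t=X'_t-X_t$ and introduce the Kraichnan operator
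$$\mathcal K_\delta\phi(y)=\frac{1-\delta}2\operatorname{tr}\big(\Gamma(y)\nabla^2\phi(y)\big)+\delta\,\Delta\phi(y).$$
The third statement, proved in Section 3, is the core of the paper.

**Theorem 5 (Effective dynamics of the separation).** *There are $0<\eta\le\kappa\le s/2$ and $C$ with the following property. Consider a $\delta$-pair and $\ell\in(0,1]$ such that $|h_0|\le\ell$ and $\delta\le\ell^{2H}$. Let $T=\ell^{s+\kappa}$. Then*
$$\mathbb E\sup_{t\le T}|h_t-h_0|^3\le C\ell^{3+\kappa+\eta}. \tag{1.8}$$
*Let $\phi$ be a Borel function with $|\phi(y)|\le B(1+|y|/\ell)^2$ on $\mathbb R^d$. Suppose that $\phi$ is $C^3$ on $\{|y-h_0|\le\ell/2\}$, with $|\nabla^j\phi|\le B\ell^{-j}$ there for $j\le3$. Then*
$$\big|\mathbb E\,\phi(h_T)-\phi(h_0)-T\,\mathcal K_\delta\phi(h_0)\big|\le CB\ell^{\kappa+\eta}. \tag{1.9}$$

A $\delta$-pair shifted by a finite stopping time is, conditionally on the past, again a $\delta$-pair. So Theorem 5 can be iterated. Given $0<\varepsilon\le r\le1/2$ and $\delta\le\varepsilon^{2H}$, define
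$$\ell(y)=(|y|^2+\varepsilon^2)^{1/2},\qquad t_0=0,\qquad \ell_k=\ell(h_{t_k}),\qquad t_{k+1}=t_k+\ell_k^{s+\kappa}. \tag{1.10}$$

Call $\phi$ *admissible* if it satisfies the hypotheses of (1.9) at every $|h_0|\le r$, with $\ell=\ell(h_0)$ and $B=C\ell^s$, where $C$ is independent of $\varepsilon$ and $r$. Since $\ell(\cdot)$ is $1$-Lipschitz, it suffices that $|\nabla^j\phi(y)|\le C\ell(y)^{s-j}$ for all $y$ and $j\le3$.

Let $N$ be a bounded stopping index for $(\mathcal F_{t_k})$ such that $|h_{t_k}|\le r$ for $k<N$. Summing (1.9), we get for admissible $\phi$
$$\mathbb E\,\phi(h_{t_N})=\phi(h_0)+\mathbb E\sum_{k<N}(t_{k+1}-t_k)\big(\mathcal K_\delta\phi(h_{t_k})+e_k\big),\qquad |e_k|\le C\ell_k^\eta. \tag{1.11}$$
Finally, (1.4) gives, for $y\neq0$ and with $c_1=c_0(1+2H\wp)/2$,
$$\mathcal K_0|y|^q=c_1\,q\,(q-q_0)\,|y|^{q-s},\qquad q_0=2-\frac{d+2H}{1+2H\wp},\qquad s-q_0=\frac{d-4\wp H^2}{1+2H\wp}. \tag{1.12}$$

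**Proof of Theorem 1 (ii).** Here $s\le q_0$. Take a $0$-pair with $h_0=0$. The function
$$\phi(y)=\frac{|y|^s}{1+|y|^{\eta/2}}$$
is increasing in $|y|$. By (1.12), as $y\to0$,
$$\mathcal K_0\phi(y)=c_1s(s-q_0)-c_1\big(s+\tfrac\eta2\big)\big(s+\tfrac\eta2-q_0\big)|y|^{\eta/2}+O(|y|^\eta).$$
Whether $s<q_0$ or $s=q_0$, it follows that $\mathcal K_0\phi(y)\le-c|y|^{\eta/2}$ for small $y\neq0$.

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Put
$$\phi_\varepsilon(y)=\phi(y)\,\chi\big(\log|y|/\log\varepsilon\big).$$
This function vanishes for $|y|\le\varepsilon$, equals $\phi$ for $|y|\ge\sqrt\varepsilon$, and is admissible. The terms of $\mathcal K_0\phi_\varepsilon$ containing derivatives of $\chi$ are bounded by $C/|\log\varepsilon|$.

Let $r$ be small and $\sqrt\varepsilon\le r$. For $\sqrt\varepsilon\le|y|\le r$, the error $C\ell(y)^\eta$ is absorbed by $-c|y|^{\eta/2}$. For $|y|\le\sqrt\varepsilon$, it is at most $C\varepsilon^{\eta/2}$. Hence, in (1.11),
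$$\mathcal K_0\phi_\varepsilon(h_{t_k})+e_k\le C/|\log\varepsilon| .$$

Fix $\bar t>0$. Let $N$ be the first $k$ such that $|h_{t_k}|\ge r$ or $t_k\ge\bar t$. It is bounded, since each step lasts at least $\varepsilon^{s+\kappa}$. By (1.11),
$$\tfrac12\,r^s\,\mathbb P(|h_{t_N}|\ge r)\le C(\bar t+1)/|\log\varepsilon| .$$
Let $\omega$ be the modulus of continuity of $h$ on $[0,\bar t]$. If $|h_{t_N}|<r$, then $t_N\geq\bar t$, all the sampled values are smaller than $r$, and all the steps are shorter than $(2r)^s$. In that case
$$\sup_{t\le\bar t}|h_t|\le r+\omega((2r)^s).$$
This inequality does not involve $\varepsilon$. Letting $\varepsilon\to0$ shows that it holds almost surely, and letting $r\to0$ gives $h\equiv0$.

Pathwise uniqueness thus holds for (1.7), and the solution is strong by the Yamada–Watanabe theorem. Every limit in law of $(X^m,X^{m'},W)$, as $m,m'\to\infty$, is a $0$-pair with $h_0=0$. So $(X^m)$ is Cauchy in probability, by the argument of [GK]. ∎

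**Proof of Theorem 1 (iii).** Here $4\wp H^2<d$. Note also that $d>2H$, including when $d=1$.

*Step 1: slightly decorrelated solutions separate.* Take a $\delta$-pair with $h_0=0$ and $\delta=\varepsilon^{2H}\le 1/2$. We have
$$\nabla^2(\ell^s)(y)=s\,\ell(y)^{-2H}\Big(I-2H\frac{yy^*}{\ell(y)^2}\Big).$$
By (1.4), and since $|y|^{2H}+\varepsilon^{2H}\ge\ell(y)^{2H}$,
$$\mathcal K_\delta(\ell^s)(y)\ge s\,\ell(y)^{-2H}\Big(\frac{c_0}4(d-4\wp H^2)|y|^{2H}+(d-2H)\varepsilon^{2H}\Big)\ge c>0 .$$

The function $\phi=\min\{\ell^s,(4r)^s\}$ is admissible, since it equals $\ell^s$ on all the balls involved. For small $r$ we have $|e_k|\le c/2$. Let $N$ be the first $k$ with $|h_{t_k}|\ge r$. Applying (1.11) to $N\wedge n$ and letting $n\to\infty$, we obtain
$$\mathbb E\,T_r\le\mathbb E\,t_N\le\frac2c\,(4r)^s,\quad\text{uniformly in }\varepsilon\le r. \tag{1.13}$$

*Step 2: removing the decorrelation.* Let $\pi(w,\cdot)$ be the conditional law of $X$ given $W=w$. Take Brownian motions $W,W'$ with correlation $1-\delta$. Given them, draw $X$ and $X'$ independently from $\pi(W,\cdot)$ and $\pi(W',\cdot)$. Call the resulting law $\mathbb P_\delta$.

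If an event $A$ depends only on the path up to time $t$, then $\pi(W,A)$ almost surely depends only on $W|_{[0,t]}$, see [KS, Section 5.3.D]. So the increments of $(W,W')$ after $t$ are independent of the past of all four processes. Thus $\mathbb P_\delta$ defines a $\delta$-pair.

For bounded continuous $f,g$ on path space,
$$\mathbb E_\delta\big[f(X)g(X')\big]=\mathbb E\big[\pi f(W)\,\pi g(W')\big]\xrightarrow[\delta\to0]{}\mathbb E\big[\pi f(W)\,\pi g(W)\big].$$
To see this, approximate $\pi g$ in $L^1$ of the Wiener measure by bounded continuous functions. The marginals being fixed, the law of $(X,X')$ under $\mathbb P_\delta$ converges to its law under $\mathbb P_0$. The functional $T_r$ is lower semicontinuous, so (1.13) gives $\mathbb E_0T_r\le Cr^s$.

Consequently, $\mathbb P_0$-almost surely, $X$ and $X'$ differ on every interval $[0,t]$. They are conditionally independent with the same conditional law, so this law has no atom. Since the law of $(X,W)$ is unique, no solution is strong.

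*Step 3: the lower bound in* (1.3). We work under $\mathbb P_0$ with $\phi=\ell^s$, for which $\mathcal K_0\phi\le C$. Let $N$ be the first $k$ with $t_k\ge T_r$. Then $t_N\le T_r+(2r)^{s+\kappa}$. By (1.8), applied at time $T_r$ with $\ell=2r$, we have $|h_{t_N}|\ge r/2$ with probability at least $1/2$ when $r$ is small. Formula (1.11) for $N\wedge n$ and Fatou's lemma give
$$\tfrac12(r/2)^s\le\varepsilon^s+C\,\mathbb E_0T_r+Cr^{s+\kappa}.$$
We conclude by letting $\varepsilon\to0$ and taking $r$ small. ∎

## 2. Analysis of the PDE: proof of Theorem 4

Fix $0<a<\alpha<H$ such that $\alpha+a>H$. If $H>1/2$, we also require $\alpha+a>1$. Fix $\theta$ with $H<\theta<\min\{1,\alpha+a\}$.

Until Section 2.4 we work with the mollified fields $P_{1/m}b$, $P_{1/m}\psi$, $P_{1/m}G$ and omit the index $m$. Constants depend on the drift only through an upper bound on $\|G\|_{C^\alpha}$, so they are uniform in $m$. Since $b_i=-\frac12\sum_j\partial_jG_{ij}$,
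$$\|\nabla^jP_tb\|_\infty\le Ct^{(\alpha-1-j)/2},\qquad j=0,1. \tag{2.1}$$

### 2.1 A commutator estimate

**Lemma 6.** *Let $f$ be a smooth scalar function with periodic gradient. For $0<t\le1$,*
$$\|P_t(b\cdot\nabla f)-(P_tb)\cdot\nabla f\|_\infty\le C\|\nabla f\|_{C^a}\,t^{(\alpha+a-1)/2}+C\|Lf\|_\infty\,t^{\alpha/2}.$$
*If $H>1/2$ or $\wp=0$, the last term can be omitted and $C$ can be taken proportional to $\|G\|_{C^\alpha}$.*

*Proof.* Write $w=\nabla f$.

*Case $H>1/2$.* Differentiating $v\mapsto P_{t-v}(P_vb\cdot P_vw)$ gives
$$P_t(b\cdot w)-P_tb\cdot P_tw=\sum_j\int_0^tP_{t-v}\big(\partial_jP_vb\cdot\partial_jP_vw\big)\,dv .$$
The integrand is bounded by $C[w]_a\,v^{(\alpha+a-3)/2}$, which is integrable since $\alpha+a>1$. It remains to use (2.1) and $\|P_tw-w\|_\infty\le C[w]_a\,t^{a/2}$.

In the two other cases we fix $x$. The commutator at $x$ is the integral of $b(y)\cdot(w(y)-w(x))$ against the heat kernel centered at $x$.

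*Case $\wp=0$.* Now $\operatorname{div}\psi=0$, so $b_i=\sum_j\partial_jK_{ij}$ with the antisymmetric matrix $K=\frac12(G^*-G)$. Since $\nabla w$ is symmetric,
$$b(y)\cdot(w(y)-w(x))=\sum_{i,j}\partial_{y_j}\Big[(K_{ij}(y)-K_{ij}(x))(w_i(y)-w_i(x))\Big].$$
The bracket is bounded by $C[w]_a|y-x|^{\alpha+a}$. An integration by parts gives the result.

*Case $\wp=1$.* Now $b=\nabla V$ with $V=-\frac12\operatorname{tr}G$. Let $E(y)=e^{2(V(y)-V(x))}$, so that $E\,Lf=\frac12\operatorname{div}(Ew)$. Then
$$b\cdot(w-w(x))=(1-E)Lf+\tfrac12\operatorname{div}\Big[(E-1)(w-w(x))+\big(E-1-2(V-V(x))\big)w(x)\Big].$$
We have $|1-E(y)|\le C|y-x|^\alpha$. The bracket is bounded by $C\|w\|_{C^a}(|y-x|^{\alpha+a}+|y-x|^{2\alpha})$. We integrate by parts again. ∎

### 2.2 Gradient bounds

Let $\rho=\lambda^{-1/2}\le1$ and $\mathcal N=\|\sigma\|_{C^a}+\|u\|_\infty/\rho$. This quantity is finite because $u$ is smooth. The equation for $u$ reads
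$$\lambda u-\tfrac12\Delta u=\sigma b,\qquad\text{or equivalently}\qquad L\Phi=\lambda u .$$
We apply Lemma 6 to the components of $\Phi$. For $t\le\rho^2$ we have $\lambda\|u\|_\infty t^{\alpha/2}\le\mathcal Nt^{(\alpha-1)/2}$. Using (2.1) for $t\le\rho^2$, and the contraction property of $P_t$ for larger $t$, we find
$$\|P_t(\sigma b)\|_\infty\le C\mathcal N\,(\sqrt t\wedge\rho)^{\alpha-1},\qquad t>0,$$
with $C$ independent of $\lambda$.

Now $u=\int_0^\infty e^{-\lambda t}P_t(\sigma b)\,dt$. Writing $P_t=P_{t/2}P_{t/2}$ and using the smoothing of the first factor, we obtain
$$\|u\|_\infty\le C\mathcal N\rho^{1+\alpha},\qquad\|\nabla u\|_\infty\le C\mathcal N\rho^\alpha,\qquad[\nabla u]_a\le C\mathcal N\rho^{\alpha-a}. \tag{2.2}$$
Thus $\mathcal N\le1+C\mathcal N\rho^{\alpha-a}$. For $\lambda$ large, this gives $\mathcal N\le2$ and $\|\nabla u\|_\infty\le1/2$. We fix such a $\lambda$ and let the constants depend on it.

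### 2.3 Expansion of the gradient

Fix $x$ and set $z=u-\sigma(x)\psi$. The left-hand side of (1.6) equals $|\nabla z(x+h)-\nabla z(x)|$. It is bounded, so we may assume $|h|\le1$. We have
$$\tfrac12P_t\Delta z(y)=\lambda P_tu(y)-\big[P_t(\sigma b)-\sigma P_tb\big](y)-(\sigma(y)-\sigma(x))P_tb(y).$$
Lemma 6 and (2.1) give the case $j=0$ of the bound
$$|\nabla^jP_t\Delta z(y)|\le Ct^{-j/2}\big(t^{(\theta-1)/2}+|y-x|^a\,t^{(\alpha-1)/2}\big),\qquad t\le1,\quad j=0,1,2 .$$
The cases $j=1,2$ follow by applying $\nabla^jP_{t/2}$ to $P_{t/2}\Delta z$.

Write $z=P_1z-\frac12\int_0^1P_t\Delta z\,dt$. The function $P_1z$ has bounded second derivatives. We use $j=1$ for $t\le|h|^2$ and $j=2$ for $t>|h|^2$:
$$\begin{aligned}|\nabla z(x+h)-\nabla z(x)|\le{}&C|h|+C\int_0^{|h|^2}\big(t^{(\theta-2)/2}+|h|^at^{(\alpha-2)/2}\big)\,dt\\&+C|h|\int_{|h|^2}^1\big(t^{(\theta-3)/2}+|h|^at^{(\alpha-3)/2}\big)\,dt\ \le\ C|h|^\theta .\end{aligned}$$
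This is (1.6) for the mollified fields, uniformly in $m$.

### 2.4 Removing the mollification

By (2.2), the sequence $(u^m)$ is relatively compact in $C^1$, and (1.6) passes to every limit point. It remains to see that there is only one.

Suppose that $H>1/2$ or $\wp=0$. The difference $w=u^m-u^{m'}$ solves
$$\lambda w-\tfrac12\Delta w=(\nabla w)\,b^m+(\nabla\Phi^{m'})(b^m-b^{m'}).$$
We apply the last assertion of Lemma 6 to both products and repeat the derivation of (2.2). This yields
$$\|\nabla w\|_{C^a}+\|w\|_\infty/\rho\le C\rho^{\alpha-a}\big(\|\nabla w\|_{C^a}+\|P_{1/m}G-P_{1/m'}G\|_{C^\alpha}\big),$$
with $C$ independent of $\lambda$. The first term on the right is absorbed if $\lambda$ was chosen large enough. The second tends to $0$, because $G$ is Hölder of some order larger than $\alpha$.

Suppose that $\wp=1$. Every limit point is a weak solution of
$$\tfrac12\operatorname{div}(e^{2V}\nabla\Phi_i)=\lambda e^{2V}u_i .$$
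The difference $w$ of two limit points is periodic. Testing against $w_i$ over a period gives $\int e^{2V}(\frac12|\nabla w_i|^2+\lambda w_i^2)=0$, so $w=0$. ∎

## 3. Averaging along the noise: proof of Theorem 5

We choose
$$\kappa=\frac12\min\Big\{\theta-H,\ \nu,\ \frac{H^2}8,\ \frac{H(1-H)}2\Big\},\qquad\eta=\frac{H\kappa}4,$$
and we now take $\alpha=H-\kappa/12$. Then $G,\sigma\in C^\alpha$, and
$$\alpha\ge H/2,\qquad 2\kappa\le\min\{\alpha(1-H),\ \alpha H/4,\ s\}. \tag{3.1}$$
Below, $x=X_0$ and $\|\cdot\|_p$ is the norm of $L^p(\mathbb P)$, for an arbitrary $p\ge2$. Constants may depend on $p$. Suprema in time are taken over $[0,T]$.

### 3.1 Reduction to a martingale

Let $Z_t=\Phi(X'_t)-\Phi(X_t)$, so that $\frac12|h_t|\le|Z_t|\le\frac32|h_t|$. By (1.7), $Z_t=Z_0+A_t+M_t$, where $|\dot A_t|\le C|Z_t|$ and $M$ is a martingale started from $0$. With $\sigma_t=\sigma(X_t)$ and $\sigma'_t=\sigma(X'_t)$, the bracket of $M$ has density
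$$Q_t=(1-\delta)(\sigma'_t-\sigma_t)(\sigma'_t-\sigma_t)^*+\delta\,(\sigma_t\sigma_t^*+\sigma'_t\sigma_t'^*).$$
In particular $|Q_t|\le C(\ell+|Z_t|)^{2\alpha}$.

The quantity $\mathcal Z=\|\sup|Z_t-Z_0|\|_p$ is at most $C$, since the coefficients of (1.7) are bounded. The Burkholder–Davis–Gundy inequality gives
$$\mathcal Z\le CT(\ell+\mathcal Z)+C\sqrt T(\ell+\mathcal Z)^\alpha\le C\ell^{5\kappa/12}(\ell+\mathcal Z),$$
because $\sqrt T\,\ell^{\alpha-1}=\ell^{5\kappa/12}$. Hence $\mathcal Z\le C\ell$ for small $\ell$, and thus for all $\ell\le1$. It follows that
$$\|\sup|h_t|\|_p\le C\ell,\qquad\|\sup|M_t|\|_p\le C\ell^{1+5\kappa/12},\qquad\|\sup|A_t|\|_p\le C\ell^{1+2\kappa}. \tag{3.2}$$
By (1.7) again,
$$\|\sup|X_t-x|\|_p\le C\sqrt T\le C\ell^{1-H}. \tag{3.3}$$

Since $Z_t=\int_0^1\sigma(X_t+vh_t)\,dv\;h_t$, we have
$$|h_t-\sigma(x)^{-1}Z_t|\le C|h_t|\,(|X_t-x|+|h_t|)^\alpha .$$
Together with (3.1)–(3.3), this gives
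$$h_t-h_0=\sigma(x)^{-1}M_t+R_t,\qquad\|\sup|R_t|\|_p\le C\ell^{1+2\kappa}. \tag{3.4}$$
In particular,
$$\|\sup|h_t-h_0|\|_p\le C\ell^{1+5\kappa/12}. \tag{3.5}$$
Taking $p=3$ proves (1.8).

### 3.2 Identification of the bracket

Let $\tau=\tau_\ell$ and $\Gamma_\delta=(1-\delta)\Gamma(h_0)+2\delta I$. We claim that
$$\big|\mathbb E\,Q_t-\sigma(x)\,\Gamma_\delta\,\sigma(x)^*\big|\le C\ell^{2H+\eta},\qquad\tau\le t\le T. \tag{3.6}$$
Fix such a $t$, and write $t'=t-\tau$ and $\zeta=W_t-W_{t'}$.

*Both solutions follow the noise on $[t',t]$.* On the one hand,
$$\Phi(X_t)-\Phi(X_{t'})=\sigma_{t'}(X_t-X_{t'})+O(|X_t-X_{t'}|^{1+\alpha}).$$
On the other hand, by (1.7), this increment equals $\sigma_{t'}\zeta+\int_{t'}^t(\sigma_v-\sigma_{t'})\,dW_v+O(\tau)$. Therefore $\|X_t-X_{t'}-\zeta\|_p\le C\tau^{(1+\alpha)/2}$.

The same holds for $X'$ with the increment of $W'$. That increment differs from $\zeta$ by at most $C\sqrt{\delta\tau}\le C\tau^{(1+\alpha)/2}$ in $L^p$, since $\delta\le\ell^{2H}\le\tau^H$. As $(1-H/8)(1+H/2)\ge1+H/4$, we obtain
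$$\|X_t-X_{t'}-\zeta\|_p+\|X'_t-X'_{t'}-\zeta\|_p\le C\ell^{1+H/4}. \tag{3.7}$$

*Replacing the increment of $\sigma$.* Define
$$\tilde S=G(X'_{t'}+\zeta)-G(X_{t'}+\zeta)=S_{h_{t'}}(X_{t'}+\zeta).$$
By (1.6),
$$|\sigma'_t-\sigma_t-\sigma(x)\tilde S|\le C|h_t|^\theta+C|X_t-x|^\alpha|h_t|^\alpha+C\,|G(X'_t)-G(X_t)-\tilde S| .$$
By (3.2), (3.3) and (3.7), the $L^p$ norm of the right-hand side is at most
$$C\big(\ell^\theta+\ell^{\alpha+\alpha(1-H)}+\ell^{\alpha+\alpha H/4}\big)\le C\ell^{\alpha+2\kappa}.$$
Both $\sigma'_t-\sigma_t$ and $\tilde S$ have $L^p$ norm at most $C\ell^\alpha$. Also, $\sigma_t$ and $\sigma'_t$ are within $C\ell^{2\kappa}$ of $\sigma(x)$ in $L^p$. Since $2\alpha+2\kappa\ge2H+\kappa$ and $\delta\le\ell^{2H}$,
$$\Big|\mathbb E\,Q_t-\sigma(x)\big((1-\delta)\,\mathbb E[\tilde S\tilde S^*]+2\delta I\big)\sigma(x)^*\Big|\le C\ell^{2H+\kappa}. \tag{3.8}$$

*Averaging.* The increment $\zeta$ is independent of $\mathcal F_{t'}$. Therefore
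$$\mathbb E[\tilde S\tilde S^*\mid\mathcal F_{t'}]=P_\tau[S_hS_h^*](X_{t'})\big|_{h=h_{t'}} .$$
On the event $\{|h_{t'}|\le2\ell\}$, this differs from $\Gamma(h_{t'})$ by at most $C\ell^{2H+\nu}$, by (1.5). The complementary event has probability at most $C\ell^6$, by (3.5) with $p$ large. By the Cauchy–Schwarz inequality it contributes at most $C\ell^3$. Lastly, the continuity bound of Proposition 3 and (3.5) give
$$\mathbb E|\Gamma(h_{t'})-\Gamma(h_0)|\le C\ell^{2H+5H\kappa/12}.$$
Inserting these three bounds in (3.8) proves (3.6).

For $t\le\tau\wedge T$, the left-hand side of (3.6) is at most $C\ell^{2\alpha}$. Moreover $\tau\le CT\ell^{7H/4-\kappa}\le CT\ell^H$. Integrating over $[0,T]$ and using $T\ell^{2H}=\ell^{2+\kappa}$, we conclude that
$$\big|\mathbb E[M_TM_T^*]-T\sigma(x)\Gamma_\delta\sigma(x)^*\big|\le C\ell^{2+\kappa+\eta}. \tag{3.9}$$

### 3.3 Conclusion

Let $J=h_T-h_0$. From (3.2), (3.4), (3.9) and (1.8),
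$$|\mathbb E J|\le C\ell^{1+\kappa+\eta},\qquad|\mathbb E[JJ^*]-T\Gamma_\delta|\le C\ell^{2+\kappa+\eta},\qquad\mathbb E|J|^3\le C\ell^{3+\kappa+\eta}.$$
For every $y\in\mathbb R^d$,
$$\big|\phi(h_0+y)-\phi(h_0)-\nabla\phi(h_0)\cdot y-\tfrac12\langle\nabla^2\phi(h_0)y,y\rangle\big|\le CB|y|^3/\ell^3 .$$
For $|y|\le\ell/2$ this is Taylor's formula. For $|y|>\ell/2$ it follows from the growth assumption on $\phi$. We take $y=J$ and pass to expectations. Since $\mathcal K_\delta\phi(h_0)=\frac12\operatorname{tr}(\Gamma_\delta\nabla^2\phi(h_0))$, this gives (1.9). ∎

## 4. Solutions with distinct starting points: proof of Theorem 2

The condition $4\wp(1+\beta)>d+2\beta$ is equivalent to $q_0>0$. We use the times (1.10) with $\varepsilon=0$. Thus $\ell_k=|h_{t_k}|$, and the sequence $(t_k)$ becomes constant if some $\ell_k$ vanishes.

**The case $q_0>0$.** Let $q=\frac12\min\{q_0,s\}$. We apply (1.9) to $|y|^q$ with $B=C\ell_k^q$. By (1.12), there are $c,r_0>0$ such that, on $\{\ell_k<r_0\}$,
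$$\mathbb E[\ell_{k+1}^q\mid\mathcal F_{t_k}]\le\ell_k^q-c\,(t_{k+1}-t_k).$$
Let $N$ be the first $k$ with $\ell_k\ge r_0$. The process $\ell_k^q+ct_k$, stopped at $N$, is a nonnegative supermartingale. Hence $\mathbb P(N<\infty)\le(|h_0|/r_0)^q$.

On $\{N=\infty\}$ the times $t_k$ have a finite limit. Then $\ell_k\to0$, so $h$ vanishes at the limit time. In case (ii) of Theorem 1 we have $q_0\ge s>0$, and pathwise uniqueness keeps the solutions together after they meet.

**The case $q_0\le0$.** Suppose first that $|h_0|=r$ is small. Set
$$q=r^{\eta/3},\qquad\phi(y)=(|y|\wedge4r)^q,$$
and let $N$ be the first $k$ with $\ell_k\ge2r$. Call step $k$ *bad* if
$$\sup_{t_k\le t\le t_{k+1}}|h_t-h_{t_k}|\ge\ell_k/2 .$$
On $\{0<\ell_k<2r\}$, estimate (1.8) gives
$$\mathbb E[\phi(h_{t_{k+1}})\mathbf 1_{\rm bad}\mid\mathcal F_{t_k}]\le C\ell_k^{q+\kappa+\eta}.$$
We combine this with (1.9) and (1.12), whose constants are uniform in $q\le1$. For small $r$ we get
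$$\mathbb E[\phi(h_{t_{k+1}})\mathbf 1_{\rm not\ bad}\mid\mathcal F_{t_k}]-\phi(h_{t_k})\ge\ell_k^{q+\kappa}(c_1q^2-Cr^\eta)\ge\tfrac12c_1q^2\ell_k^{q+\kappa}.$$

So $\phi(h_{t_k})$, stopped at $N$ and set to $0$ after a bad step, is a bounded submartingale. If $N=\infty$ and no step is bad, then $\sum_k\ell_k^{q+\kappa}<\infty$ almost surely, and the submartingale tends to $0$. Therefore
$$r^q\le(4r)^q\,\mathbb P(N<\infty\text{ and no step before }N\text{ is bad}).$$
Thus, with probability at least $4^{-q}\ge1-2r^{\eta/3}$, the process $|h|$ reaches $2r$ without vanishing.

We iterate over dyadic scales. For $j>i$ with $i$ large, and starting from $|h_0|=2^{-j}$, the probability that $h$ vanishes before $|h|$ reaches $2^{-i}$ is at most $C2^{-i\eta/3}$.

Now let $h_0\ne0$ be arbitrary. Let $\varsigma$ be the first zero of $h$, and $\varsigma_j$ the first time at which $|h|=2^{-j}$. On $\{\varsigma<\infty\}$, continuity implies that $|h|<2^{-i}$ on $[\varsigma_j,\varsigma]$ for all large $j$. The previous bound, applied at $\varsigma_j$, and Fatou's lemma give $\mathbb P(\varsigma<\infty)\le C2^{-i\eta/3}$. We let $i\to\infty$. ∎

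## Appendix A. Estimates for the Gaussian field: proof of Proposition 3

In this appendix, $\mathbf E$ and $\mathbf{Var}$ refer to the randomness of $b$.

### A.1 The matrix $\Gamma$

In polar coordinates,
$$\Gamma(h)=c_H\int_{\mathbb S^{d-1}}|e\cdot h|^{2H}\,\Pi_e\,de,\qquad c_H>0 .$$
The continuity bound follows from $\big||v|^{2H}-|v'|^{2H}\big|\le|v-v'|^H(|v|^H+|v'|^H)$.

We have $\operatorname{tr}\Pi_e=1$. The Beta integral gives
$$\frac{\int_{\mathbb S^{d-1}}|e_1|^{2H+2}\,de}{\int_{\mathbb S^{d-1}}|e_1|^{2H}\,de}=\frac{1+2H}{d+2H}.$$
For $d\ge2$ and $|h|=1$, it follows that
$$\frac{\langle\Gamma(h)h,h\rangle}{\operatorname{tr}\Gamma(h)}=\wp\,\frac{1+2H}{d+2H}+\frac{1-\wp}{d-1}\cdot\frac{d-1}{d+2H}=\frac{1+2H\wp}{d+2H}.$$
This proves (1.4), the case $d=1$ being immediate.

### A.2 The mean

From (1.2),
$$G(x)=2\sum_{k\ne0}|k|^{-H-d/2}\,\Pi_k^{1/2}\big(\xi'_k\cos k\cdot x-\xi_k\sin k\cdot x\big)\frac{k^*}{|k|}.$$
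Hence $\mathbf E[S_h(x)S_h(x)^*]=\sum_{k\ne0}f_h(k)$, where
$$f_h(k)=8(1-\cos k\cdot h)\,|k|^{-d-2H}\,\Pi_k .$$
This sum is $O(|h|^{2H})$. By Kolmogorov's criterion, $G\in C^\alpha$ almost surely for all $\alpha<H$.

For $k\in\mathbb R^d\setminus\{0\}$,
$$|\nabla f_h(k)|\le C|k|^{-d-2H}\,|h|\min\{1,|k||h|\}\le C|h|^{1+H}|k|^{-d-H}.$$
The integral of $f_h$ over the unit cube centered at $0$ is $O(|h|^2)$. Comparing the sum with the integral cube by cube, we get
$$\big|\mathbf E[S_h(x)S_h(x)^*]-\Gamma(h)\big|\le C|h|^{1+H},\qquad|h|\le2. \tag{A.1}$$

### A.3 The fluctuations

Let $\ell\le1$ be a power of $2$. Let $\tau=\ell^{2-H/4}$ and $|h|\le2\ell$. The covariance between an entry of $S_h(y)$ and an entry of $S_h(y')$ has the form $\sum_kc_k\cos k\cdot(y-y')$, with
$$|c_k|\le w_k:=C|k|^{-d-2H}\min\{1,\ell|k|\}^2 .$$
Let $U$ be an entry of $P_\tau[S_hS_h^*](x)$. Wick's formula gives
$$\mathbf{Var}\,U\le C\sum_{k,k'}w_kw_{k'}\,e^{-\tau|k-k'|^2}.$$

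We have $\sum_kw_k\le C\ell^{2H}$ and $w_k\le C\ell^{1+H}|k|^{1-H-d}$. We split the sum over $k'$ at $|k'|=\tau^{-1/2}$, and use $\sum_{k'}e^{-\tau|k-k'|^2}\le C\tau^{-d/2}$ for the outer part. This gives
$$\sup_k\sum_{k'}w_{k'}\,e^{-\tau|k-k'|^2}\le C\ell^{1+H}\tau^{-(1-H)/2}.$$
Consequently,
$$\mathbf{Var}\,U\le C\ell^{4H}(\ell/\sqrt\tau)^{1-H}=C\ell^{4H+4\nu}.$$

The variable $U-\mathbf EU$ belongs to the second Wiener chaos, on which all $L^p$ norms are equivalent [Ja, Theorem 5.10]. For every $p$, it therefore exceeds $\ell^{2H+\nu}$ in absolute value with probability at most $C_p\ell^{p\nu}$.

Take a net of mesh $\ell^{6/H}$ in $\{(x,h):x\in[0,2\pi]^d,\ |h|\le2\ell\}$. Its cardinality is polynomial in $1/\ell$. By the Borel–Cantelli lemma and (A.1), estimate (1.5) holds almost surely on these nets, for all dyadic $\ell$ and with a finite random constant.

Moving from $(x,h)$ to the nearest point of the net changes the left-hand side of (1.5) by at most $C\ell^3$. This follows from $G\in C^{H/2}$ and the continuity bound for $\Gamma$. So (1.5) holds for dyadic $\ell$, and the general case follows by replacing $\ell$ with $\bar\ell$. ∎
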